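\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Ter}[equation]{Terminology}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Rem}[equation]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Kos}{Kos}
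\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\colim}{colim}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\unit}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathbf f}
\newcommand{\ser}[1]{\langle #1\rangle}

\begin{document}

\title{The tensor triangular geometry of algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Balmer spectrum of the category of perfect complexes on an algebraic stack with affine diagonal which is regular or has the resolution property. The stack may be of finite type over any noetherian ring, and its stabilizers need not be finite or linearly reductive. The primes are indexed by points of the stack together with a ``flow'' in the stabilizer, meaning a one-parameter subgroup whose parameter is allowed fractional exponents. The topology is that of the moduli space of such pairs. For a stack which is neither regular nor has the resolution property, we show that the spectrum is still a quotient of this space. In characteristic $p$ we deduce Quillen's $F$-isomorphism theorem for all stacks with the resolution property: up to inseparability, the cohomology ring is the ring of functions on the space of flows, and the graded comparison map is its affinization.
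\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the Balmer spectrum $\Spc(\cX)\coloneqq\Spc(\Perf(\cX))$ of an algebraic stack. By a \emph{stack} we will always mean an algebraic stack with affine diagonal which is of finite type over a noetherian ring. Given a geometric point $x$ of characteristic $p$, a \emph{flow} at $x$ is a solution of $v(t_1+t_2)=v(t_1)v(t_2)$ in the stabilizer of $x$, where $v$ is a series in the variables $t^{1/p^i}$ and $t^p=0$. In the general linear group the flows are the infinite products
\begin{equation}\label{eq:product}
	v(t)=\prod_{i\ge 0}\exp(t^{1/p^i}\theta_i)
\end{equation}
in which $\theta_0,\theta_1,\ldots$ are commuting matrices with $\theta_i^p=0$. The coefficient of $t$ in $v$ turns the fiber $M_x$ of a perfect complex into a complex of $K[u]/u^p$-modules, and those $M$ for which this complex is perfect form a prime ideal $\cP(x,v)$. In characteristic zero there is only the trivial flow, whose prime is the kernel of $M\mapsto M_x$. The pairs $(x,v)$ form a topological space $\Pi(\cX)$, whose basic closed sets we call \emph{admissible} (Definition~\ref{def:admissible}). Let $\overline\Pi(\cX)$ be its largest $T_0$ quotient. The main result is:

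\begin{Thm}\label{thm:intro-main}
	Let $\cX$ be a stack which either has the resolution property or is a locally closed substack of a regular stack. Then $(x,v)\mapsto\cP(x,v)$ induces a homeomorphism
	\[
		\overline\Pi(\cX)\xrightarrow{\ \sim\ }\Spc(\cX).
	\]
	Hence the thick tensor-ideals of $\Perf(\cX)$ are in bijection with the unions of admissible subsets of $\Pi(\cX)$.
\end{Thm}

The two cases are Theorem~\ref{thm:resolution} and Theorem~\ref{thm:regular}. The first includes every quotient of a quasi-projective scheme over a field by a linearized action of an affine algebraic group. The second includes all smooth stacks over a field or over $\bZ$, whether or not they have enough vector bundles.

The published computations of $\Spc(\cX)$ are of two kinds. In the first, the spectrum is the underlying space $|\cX|$. This is Thomason's theorem for schemes \cite{Tho97}, which Hall \cite{Hal16} extended to tame stacks and Hall and Rydh \cite{HR17} extended to concentrated stacks satisfying their Thomason condition. In the second, the spectrum is the homogeneous spectrum of the cohomology ring. This holds for finite groups \cite{BCR97}, for finite group schemes \cite{FP07} and, by work of Lau \cite{Lau23,Lau26}, for stacks with a finite flat cover by an affine scheme. Once a stabilizer in characteristic $p$ contains $\Ga$, the first description fails and the second need not hold. For linear algebraic groups, Friedlander \cite{Fri15,Fri23} has developed a support theory and has used it to classify those ideals which are determined on Frobenius kernels, in terms of the subsets which happen to be realizable as supports. Theorem~\ref{thm:intro-main} also has to say which subsets are realizable, and how primes specialize when the stabilizer jumps or the characteristic changes. Examples~\ref{exa:jump} and~\ref{exa:integral} illustrate the answer.

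Much of the theorem survives with no hypothesis on the stack:

\begin{Thm}\label{thm:intro-general}
	Let $\cX$ be any stack. Every prime of $\Perf(\cX)$ is of the form $\cP(x,v)$, and a subset of $\Spc(\cX)$ is the support of a perfect complex if and only if its preimage in $\Pi(\cX)$ is admissible. In particular, $\overline\Pi(\cX)\to\Spc(\cX)$ is a homeomorphism as soon as it is injective.
\end{Thm}

See Theorem~\ref{thm:surjective} and Theorem~\ref{thm:general}. The starting point here is the theorem of Sanders \cite[Theorem~1.2]{San25} that a faithful geometric functor induces a spectral quotient map. We adapt his argument to proper covers and combine it with a Chow lemma for stacks. We do not know whether the map is injective for the singular stacks not covered by Theorem~\ref{thm:intro-main}.

\subsection*{The comparison map}
A central concern of \cite{San25} is to understand the fibers of the graded comparison map, which in our case is
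\[
	\rho:\Spc(\cX)\to\Spec^h H^*(\cX,\cO).
\]
If $\cX=[X/\GL_n]$ is defined over $\Fp$, the pairs $(x,v)$ with $x\in X$ are the points of a scheme $V$, and every even cohomology class defines an invariant function on $V$. Recall that an \emph{$F$-isomorphism} is a homomorphism of $\Fp$-algebras whose kernel consists of nilpotent elements and whose image contains a $p^m$-th power of every element.

\begin{Thm}\label{thm:intro-quillen}
	Let $\cX=[X/\GL_n]$ be a stack over $\Fp$ with $X$ quasi-affine. Then
	\[
		H^{\mathrm{even}}(\cX,\cO)\to\Gamma(V,\cO)^{\GL_n}
	\]
	is an $F$-isomorphism, and $\rho$ sends $\cP(x,v)$ to the ideal generated by the homogeneous classes which vanish at $(x,v)$.
\end{Thm}

This is Theorem~\ref{thm:quillen}. It extends the theorems of Quillen \cite{Qui71} for finite groups and of Suslin, Friedlander and Bendel \cite{SFB97a,SFB97b} for infinitesimal group schemes. In particular it describes the spectra of the rings $H^*(G,A)$, for a reductive group $G$ acting on a finitely generated algebra $A$, whose finite generation is due to Touz\'e and van der Kallen \cite{TvdK10}. For the stacks $[\Spec(A)/G]$ it follows that $\rho$ is a closed quotient map with local fibers (Corollary~\ref{cor:git}). This is the conclusion which \cite[Theorem~1.5]{San25} reaches for the ungraded comparison map of a connective unigenic category.

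\subsection*{Methods}
Flows generalize the infinitesimal one-parameter subgroups of \cite{SFB97a}, and infinite sequences of commuting matrices already index the supports in \cite{Fri15}. The ring of series is suggested by the work of Abhyankar \cite{Abh56} and Kedlaya \cite{Ked01} on algebraic power series. It lets \'etale and infinitesimal subgroups lie in a single family, which is essential when stabilizers vary.

To see that every prime comes from a flow, we pass to residual gerbes, as Lau does in \cite{Lau26}, and then use Steenrod operations in the manner of Serre \cite{Ser65}. The main difficulty is to construct a perfect complex with a prescribed support, since cohomology classes are too scarce for this purpose. We prove that the support of the Steinberg module is exactly the locus $\theta_0=0$. We then translate this locus by a variable nilpotent matrix and push forward along a projective bundle.

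\subsection*{Outline of the document}
Section~\ref{sec:flows} introduces flows and supports, and Section~\ref{sec:primes} shows that flows account for all primes. Direct images and the Steinberg module are treated in Sections~\ref{sec:direct} and~\ref{sec:steinberg}. Stacks with the resolution property are handled in Section~\ref{sec:realization} and general stacks in Section~\ref{sec:envelopes}, which completes Part~\ref{part:I}. Part~\ref{part:II} contains the $F$-isomorphism theorem (Section~\ref{sec:comparison}) and examples (Section~\ref{sec:examples}).

\subsection*{Notation and conventions}
\begin{enumerate}
	\item The letters $K$ and $K'$ denote algebraically closed fields. The stabilizer of $x\in\cX(K)$ is $G_x$, and $M_x\in\Perf(BG_x)=\mathrm D^b(\operatorname{rep}G_x)$ is the derived fiber of $M$.
	\item A stack has the \emph{resolution property} if every coherent sheaf is a quotient of a vector bundle. Equivalently, it is of the form $[X/\GL_n]$ with $X$ quasi-affine \cite{Tot04,Gro17}. Then $\Perf(\cX)$ is the bounded derived category of vector bundles.
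	\item A subset of a spectral space is \emph{Thomason closed} if its complement is quasi-compact open. In the spectrum of a rigid tt-category these are the supports of objects. Moreover, $\supp(a)\subseteq\supp(b)$ if and only if $a$ lies in the thick tensor-ideal $\ser b$, and thick tensor-ideals correspond to unions of Thomason closed sets \cite{Bal05}.
	\item A homogeneous class $r$ lies in $\rho(\cP)$ if and only if $\cone(r)\notin\cP$ \cite{Bal10}. Other terminology is as in \cite{San25}.
\end{enumerate}

\part{The spectrum of a stack}\label{part:I}

\section{Flows and supports}\label{sec:flows}

\begin{Not}
	Fix a prime $p$. Each $\alpha\in\bZ[1/p]\cap[0,p)$ has a finite expansion $\alpha=\sum_{i\ge0}a_ip^{-i}$ with $0\le a_i<p$; let $s(\alpha)\coloneqq\sum a_i$. For an $\Fp$-algebra $A$, let $A\ser t$ be the set of formal sums $\sum c_\alpha t^\alpha$ with $c_\alpha\in A$ such that $s$ is bounded on $\{\alpha\mid c_\alpha\neq0\}$. We multiply by adding exponents, with $t^p=0$. The ring $A\ser{t_1,t_2}$ is defined in the same way.
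\end{Not}

\begin{Rem}
	The product makes sense. Indeed, $s$ is subadditive. Moreover, if $\alpha+\alpha'\in p^{-r}\bZ$ and the last nonzero digit of $\alpha$ is in position $j>r$, then a carry occurs in each of the positions $r+1,\ldots,j$, so that $j-r\le s(\alpha)+s(\alpha')$. Thus each coefficient of a product involves only finitely many coefficients of the factors, and identities may be checked on finite sums. In particular, $(\sum c_\alpha t^\alpha)^p=\sum c_\alpha^pt^{p\alpha}$, and $t^{1/p^i}\mapsto t_1^{1/p^i}+t_2^{1/p^i}$ defines a ring homomorphism $A\ser t\to A\ser{t_1,t_2}$. For $c\in K$ we also have the endomorphism $t^\alpha\mapsto c^\alpha t^\alpha$ of $K\ser t$.
\end{Rem}

\begin{Def}
	A \emph{flow} in a group scheme $G$ over $A$ is an element $v\in G(A\ser t)$ such that $v(t_1+t_2)=v(t_1)v(t_2)$ in $G(A\ser{t_1,t_2})$. For $A=K$ and $c\in K^\times$ we call $v(ct)$ a \emph{rescaling} of $v$. In characteristic zero we allow only the trivial flow $v=1$.
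\end{Def}

\begin{Lem}\label{lem:GL}
	Let $A$ be a reduced $\Fp$-algebra. Formula \eqref{eq:product}, with $\exp(z)=\sum_{j<p}z^j/j!$, is a bijection between flows in $\GL_n$ over $A$ and sequences $(\theta_i)_{i\ge0}$ of commuting $n\times n$ matrices over $A$ with $\theta_i^p=0$.
\end{Lem}

\begin{proof}
	Write $v=\sum v_\alpha t^\alpha$. The defining equation says that $v_\alpha v_{\alpha'}$ equals $\prod_i\binom{a_i+a_i'}{a_i}v_{\alpha+\alpha'}$ if the addition of $\alpha$ and $\alpha'$ involves no carry, and is zero otherwise. Since $v_0$ is invertible, this amounts to saying that the matrices $\theta_i\coloneqq v_{p^{-i}}$ commute, that $\theta_i^p=0$, and that $v_\alpha=\prod_i\theta_i^{a_i}/a_i!$. Conversely, a product of $n$ commuting nilpotent matrices over a reduced ring is zero, so any such sequence gives a series in which $s(\alpha)<n$. Its inverse is $v(-t)$.
\end{proof}

\begin{Rem}\label{rem:rank}
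	We will use the following facts about rank varieties. Let $\Lambda=K[w_1,\ldots,w_m]/(w_1^p,\ldots,w_m^p)$, with maximal ideal $\fm$, and let $M,N\in\mathrm D^b(\operatorname{mod}\Lambda)$.
	\begin{enumerate}
		\item For $u\in\fm$, whether $M$ is perfect over $K[u]/u^p$ depends only on the class of $u$ in $\fm/\fm^2$. Let $\rk(M)$ be the set of classes for which it is not.
		\item We have $M\in\thick(N)$ if and only if $\rk(M)\subseteq\rk(N)$. In particular, a module $M$ is free if and only if $\rk(M)\subseteq\{0\}$.
	\end{enumerate}
	See \cite{Car83,AS82,BCR97,CI15}. Statement (a) is usually given for modules and for $u\notin\fm^2$. A complex agrees with a shifted module up to a perfect $\Lambda$-complex, and the case $u\in\fm^2$ follows by adding to $u$ a new variable which acts as zero.
\end{Rem}

\begin{Def}
	Let $\Pi(\cX)$ be the set of pairs $(x,v)$, with $x\in\cX(K)$ and $v$ a flow in $G_x$, taken up to isomorphism, extension of $K$ and rescaling. It is covariant in $\cX$. In characteristic $p$, the coefficient of $t$ in $v$ is a natural endomorphism $\theta(v)$ of the representations of $G_x$, and $\theta(v)^p=0$ by Lemma~\ref{lem:GL}. For $M\in\Perf(\cX)$, let
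	\[
		\sigma(M)\coloneqq\{(x,v)\mid M_x\text{ is not perfect over }K[u]/u^p\text{, where }u=\theta(v)\}.
	\]
	For $v=1$ the condition says $M_x\neq0$, and we take this as the definition in characteristic zero. Set $\cP(x,v)\coloneqq\{M\mid(x,v)\notin\sigma(M)\}$.
\end{Def}

\begin{Prop}
	Each $\cP(x,v)$ is a prime ideal. Thus we have a natural map $\pi:\Pi(\cX)\to\Spc(\cX)$ with $\pi^{-1}(\supp M)=\sigma(M)$.
\end{Prop}

\begin{proof}
	It is a thick subcategory not containing $\unit$, so we need to see that $\sigma(M\otimes N)=\sigma(M)\cap\sigma(N)$. This is clear in characteristic zero. In characteristic $p$, the coefficients of $v$ act on the complexes $M_x$ and $N_x$ through an algebra $\Lambda$ as in Remark~\ref{rem:rank}. On $M_x\otimes N_x$, the operator $\theta(v)$ is the finite sum $\sum_{\alpha+\alpha'=1}v_\alpha\otimes v_{\alpha'}$. This is congruent to $v_1\otimes1+1\otimes v_1$ modulo the square of the maximal ideal of $\Lambda\otimes\Lambda$. By Remark~\ref{rem:rank}(a) we may therefore work over the Hopf algebra $K[u]/u^p$ with $u$ primitive. There the perfect complexes form an ideal, and it is prime because every other complex generates the whole category by Remark~\ref{rem:rank}(b).
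\end{proof}

\begin{Def}\label{def:admissible}
	A \emph{family} over an $\Fp$-algebra $A$ consists of $x\in\cX(A)$ and a flow in its automorphism group. It determines a map $\Spec(A)\to\Pi(\cX)$. For $Z\subseteq\Pi(\cX)$, let $Z_p$ be its part in characteristic $p$, and let $Z^0\coloneqq\{x\mid(x,1)\in Z\}\subseteq|\cX|$. We call $Z$ \emph{admissible} if:
	\begin{enumerate}
		\item $Z^0$ is closed;
		\item for every family, the preimage of $Z$ in $\Spec(A)$ is Thomason closed; and
		\item for all but finitely many $p$, the set $Z_p$ consists of all pairs $(x,v)$ of characteristic $p$ with $x\in Z^0$.
	\end{enumerate}
	Admissible sets are stable under finite unions, finite intersections and preimages. We take them as a basis for the closed sets of $\Pi(\cX)$.
\end{Def}

\begin{Rem}\label{rem:coordinates}
	Suppose $\cX=[X/\GL_n]$ with $X$ quasi-affine. A flow $v$ in $\GL_n$ fixes $x\in X$ if and only if $g(vx)=g(x)$ for all $g\in\Gamma(X,\cO)$, and each coefficient of $g(vx)$ is a regular function of $x$ and of finitely many $\theta_i$. Hence the pairs $(x,v)$ of characteristic $p$ with $vx=x$ form a reduced closed subscheme
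	\[
		V_p\subseteq X_{\Fp}\times\textstyle\prod_{i\ge0}\gl_n.
	\]
	Its affine opens carry tautological families, and every family over a reduced ring is Zariski locally pulled back from these. So condition (b) says that, for each $p$, the preimage of $Z$ in $V_p$ is defined by finitely many equations. The subsets of $V_p$ which come from $\Pi(\cX)$ are those stable under $\GL_n$ and rescaling.
\end{Rem}

\begin{Lem}\label{lem:closed}
	If $\cX$ has the resolution property then $\sigma(M)$ satisfies conditions \textup{(a)} and \textup{(b)} for all $M\in\Perf(\cX)$. In particular, $V_p\to\Spc(\cX)$ is a spectral map.
\end{Lem}

\begin{proof}
	The set $\sigma(M)^0$ is the ordinary support. Represent $M$ by a bounded complex of vector bundles. Given a family, $x^*M$ is a complex of finite projective $A$-modules with an endomorphism $\theta$ such that $\theta^p=0$. Totalizing
	\[
		\cdots\to x^*M\xrightarrow{\theta}x^*M\xrightarrow{\theta^{p-1}}x^*M\to\cdots
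	\]
	gives a $2$-periodic complex of finite projective $A$-modules whose fibers compute Tate cohomology over $K[u]/u^p$. The preimage of $\sigma(M)$ is the locus where the fiber is not exact. This is locally defined by finitely many minors.
\end{proof}

\begin{Ter}
	Let $K$ have characteristic $p$. An affine group scheme of finite type over $K$ is \emph{elementary} if it embeds in some $\Ga^m$. By \cite[IV, \S3, no.~6]{DG70} this holds if and only if it is commutative with trivial Verschiebung, and if and only if it is a product of copies of $\Ga$, its Frobenius kernels $\mathbb G_{a(r)}$, and $\bZ/p$. For any $H$ we write $L(H)\coloneqq\Hom(H,\Ga)=H^1(H,K)$, and $F\ell$ denotes the composite of $\ell\in L(H)$ with the Frobenius of $\Ga$. We let $A_m\subset K[\Ga]=K[y]$ be the subrepresentation of polynomials of degree less than $p^m$.
\end{Ter}

\begin{Lem}\label{lem:elementary}
	Every flow in an affine group scheme $G$ of finite type over $K$ lies in an elementary subgroup. Moreover, if $E$ is elementary then:
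	\begin{enumerate}
		\item $\pi:\Pi(BE)\to\Spc(BE)$ is surjective.
		\item If a flow $v$ over $K$ and a flow $w$ over $K'\supseteq K$ define the same prime of $\Perf(BE)$, then $w$ is a rescaling of $v$.
	\end{enumerate}
\end{Lem}

\begin{proof}
	The map $K\ser t\otimes K\ser t\to K\ser{t_1,t_2}$ is injective, so the image of $v:K[G]\to K\ser t$ is a cocommutative quotient Hopf algebra. Its elements are separated by the coefficient functionals, and the $p$-th convolution power of the coefficient of $t^\alpha$ is zero for $\alpha>0$. Hence the corresponding subgroup has trivial Verschiebung.

	For a flow $v$ in $E$, let $\phi_v(\ell)$ be the coefficient of $t$ in $\ell(v)$. Then $v\mapsto\phi_v$ is a bijection onto the dual space of $L(E)$. Indeed, the flows in $\Ga$ are the series $\sum_{i\ge0}b_it^{1/p^i}$, and $\phi_v(F^iy)=b_i^{p^i}$. Such a flow lies in $\mathbb G_{a(r)}$ if and only if $b_i=0$ for $i\ge r$, and it lies in $\bZ/p$ if and only if $b_{i+1}^p=b_i$ for all $i$.

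	The coalgebra $K[E]$ is an increasing union of subcoalgebras $C$ whose duals are algebras $\Lambda$ as in Remark~\ref{rem:rank}; for a factor $\Ga$ use the $A_m$. On $C$-comodules, $\theta(v)$ acts through an element of $\fm$ whose class in $\fm/\fm^2=(L(E)\cap C)^\vee$ is the restriction of $\phi_v$. By Remark~\ref{rem:rank}, $\sigma(M)\subseteq\sigma(N)$ implies $M\in\thick(N)$. So the image of the spectral map $V_p\to\Spc(BE)$ meets every nonempty constructible set. Since this image is proconstructible, (a) follows.

	The same description shows that $v\in\sigma(\ell^*A_1)$ if and only if $\phi_v(\ell)=0$. In the situation of (b), $\phi_v$ and $\phi_w$ therefore have the same kernel in $L(E)$. This kernel has codimension at most one, so $\phi_w=c\phi_v$ for some $c\in K'^\times$. That is, $w(t)=v(ct)$.
\end{proof}

\section{Every prime comes from a flow}\label{sec:primes}

\begin{Not}
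	Let $\cT(\cX)$ be the ind-completion of $\Perf(\cX)$. A morphism $f:\cY\to\cX$ induces a geometric functor $f^*:\cT(\cX)\to\cT(\cY)$, whose right adjoint $f_*$ satisfies the projection formula, and a spectral map $\varphi:\Spc(\cY)\to\Spc(\cX)$. A prime \emph{lifts to $\cY$} if it is in the image of $\varphi$. The restricted Yoneda functor $h:\mathrm D^+_{\mathrm{qc}}(\cX)\to\cT(\cX)$ is exact and is the identity on perfect complexes. It satisfies $h\circ Rf_*\cong f_*\circ h$ by adjunction, and it preserves filtered colimits of quasi-coherent sheaves because cohomology does. We write $\ff_\cP$ for the idempotent of the finite localization which annihilates $\cP$.
\end{Not}

\begin{Rem}\label{rem:surjectivity}
	Two criteria for lifting primes will be used. A tt-functor of rigid categories which detects $\otimes$-nilpotence of morphisms is surjective on spectra \cite[Theorem~1.3]{Bal18}. This applies whenever $\cO\to Rf_*\cO$ is split monic, for instance to an extension of the ground field. Also, a jointly conservative family of geometric functors is jointly surjective on spectra \cite{BCHS24}.
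\end{Rem}

\begin{Lem}\label{lem:gerbes}
	Every prime of $\Perf(\cX)$ lifts to $BG_x$ for some geometric point $x$.
\end{Lem}

\begin{proof}
	For each point of $|\cX|$, extend its residual gerbe to an algebraic closure of the residue field. The result has the form $BG_x$. We show that the restrictions to these stacks are jointly conservative. Suppose they all annihilate $T\in\cT(\cX)$. By the projection formula, $T\otimes h(Rj_*\mathcal G)=0$ for each quasi-coherent sheaf $\mathcal G$ on a residual gerbe, with $j$ the inclusion of the gerbe.

	We prove that $T\otimes h(\cF)=0$ for all coherent $\cF$ by noetherian induction on the support. After filtering $\cF$ we may assume that it is a sheaf on an integral closed substack, with generic gerbe $j$. The cone of $\cF\to Rj_*j^*\cF$ is bounded, and its cohomology sheaves are filtered unions of coherent sheaves with smaller support. This completes the induction, and $\cF=\cO$ gives $T=0$.
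\end{proof}

\begin{Lem}\label{lem:criterion}
	Let $f^*:\cT\to\cS$ be a geometric functor and $N\in\cS^c$. If $\cP\notin\varphi(\supp N)$ then there is a compact $a\notin\cP$ such that $a\otimes\ff_\cP\otimes f_*N=0$.
\end{Lem}

\begin{proof}
	The set $\{\cP\}$ is the filtered intersection of the constructible sets $\supp(a)\setminus\supp(b)$ with $a\notin\cP$ and $b\in\cP$. By compactness of the constructible topology, one of them misses $\varphi(\supp N)$. Then $f^*a\otimes N\in\ser{f^*b}$, and this ideal is annihilated by $f^*\ff_\cP$. Now apply $f_*$.
\end{proof}

Until Proposition~\ref{prop:elementary}, $H$ is an affine group scheme of finite type over a field $K$ of characteristic $p$. We call $\cP\in\Spc(BH)$ \emph{rational} if there is a $K$-algebra homomorphism $\chi:H^*(H,K)\to K$ such that a homogeneous class $r$ lies in $\rho(\cP)$ if and only if $\chi(r)=0$.

\begin{Lem}\label{lem:rational}
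	Every $\cP\in\Spc(BH)$ lifts to a rational prime of $BH_{K'}$ for some $K'\supseteq K$.
\end{Lem}

\begin{proof}
	Let $R=H^*(H,K)$, let $\mathfrak p=\rho(\cP)$, and let $\kappa$ be the degree zero part of the graded fraction field of $R/\mathfrak p$. Choose fractions $z_j=r_j/s_j\in R_{\mathfrak p}$ of even classes which lift a transcendence basis of $\kappa$ over $K$. Let $K_1=K(c_j)$ be purely transcendental on the same index set, and let $f:BH_{K_1}\to BH$.

	Let $N$ be the tensor product of finitely many of the objects $\cone(r_j-c_js_j)$, without repetition. For $a\notin\cP$, the group $D=\Hom^*(a,a\otimes\ff_\cP)$ is a nonzero $R_{\mathfrak p}$-module, and hence a vector space over $K(z_j)$. Thus
	\[
		\Hom^*(a,a\otimes\ff_\cP\otimes f_*\unit)=D\otimes_KK_1
	\]
	is free over $K(z_j)\otimes_KK_1$. In this ring the $z_j-c_j$ form a regular sequence and generate a proper ideal. So $\Hom^*(a,a\otimes\ff_\cP\otimes f_*N)$ is the corresponding quotient, which is not zero. By Lemma~\ref{lem:criterion} and compactness, $\cP$ lifts to a prime $\cP_1$ such that $\rho(\cP_1)$ contains every $r_j-c_js_j$.

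	Lift $\cP_1$ to a prime $\cP'$ over the algebraic closure $K'$ of $K_1$. The degree zero part of the graded fraction field of $(R\otimes K')/\rho(\cP')$ is generated by $K'$ and $\kappa$, and $z_j=c_j$ there. It is therefore algebraic over $K'$, and so equal to $K'$. The graded fraction field is thus $K'$ or $K'[e^{\pm1}]$, and we obtain $\chi$ by setting $e=1$.
\end{proof}

\begin{Rem}\label{rem:steenrod}
	The ring $H^*(H,K)$ carries natural, additive, Frobenius-semilinear Steenrod operations $P^m$ and $\beta P^m$ (or $\mathrm{Sq}^m$ if $p=2$). They satisfy the Cartan formula and the instability conditions; see \cite{May70} and \cite[\S1]{SFB97b}. For $\ell\in L(H)$ put $\beta(\ell)\coloneqq\beta P^0\ell\in H^2(H,K)$, or $\beta(\ell)\coloneqq\mathrm{Sq}^1\ell=\ell\cdot\ell$ if $p=2$. The operation $P^0$ (or $\mathrm{Sq}^0$) sends $\ell$ to $F\ell$ and $\beta(\ell)$ to $\beta(F\ell)$, and for odd $p$ all the $\beta P^m$ annihilate $\beta(\ell)$. Up to a nonzero scalar, $\beta(\ell)$ is the pullback of the extension
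	\[
		0\to K\to A_1\xrightarrow{d/dy}A_1\to K\to0.
	\]
	If $H$ is elementary then $H^2(H,K)$ is spanned by the products $\ell\ell'$ and the classes $\beta(\ell)$. This follows from the K\"unneth formula and the standard computations for the three kinds of factor; see \cite[I.4]{Jan03}.
\end{Rem}

\begin{Lem}\label{lem:torsor}
	Let $\ell\in L(H)$ and suppose that $\beta(F^i\ell)\in\rho(\cP)$ for all $i\ge0$. Then $\cP$ lifts to $B(\ker\ell)_{K'}$ for some $K'\supseteq K$.
\end{Lem}

\begin{proof}
	Put $q=p^m$ and let $\xi:(A_m/K)[-1]\to\unit$ be the fiber of $\unit\to A_m$. We first show that $\xi^{\otimes q}\otimes A_m=0$, by a vanishing line argument in the spirit of \cite{HS98}. We may compute with graded representations of $\Ga$. Let $O=K[y^q]$. Since $A_m\otimes O\cong K[y]$, the representation $A_m$ has an injective resolution with $j$-th term $A_m\otimes O\otimes(O/K)^{\otimes j}$. The $q$-th term lies in degrees at least $q^2$, whereas $(A_m/K)^{\otimes q}\otimes A_m$ lies in degrees at most $q^2-1$. So the relevant $\mathrm{Ext}^q$ group is zero.

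	By Remark~\ref{rem:steenrod}, $\cone(\beta(F^i\ell))$ is built from $(F^i\ell)^*A_1$. So the hypothesis implies that $\ell^*A_m\cong\bigotimes_{i<m}(F^i\ell)^*A_1$ is not in $\cP$, for any $m$.

	Suppose $\cP$ does not lift along $f:[\Ga/H]\to BH$, where $H$ acts through $\ell$ by translation. We have $f_*\unit=\colim_m\ell^*A_m$. By Lemma~\ref{lem:criterion} there are $a\notin\cP$ and $m$ such that $a\to a\otimes\ell^*A_m$ is zero in $\Perf(BH)/\cP$. In this quotient $a\otimes\ell^*\xi$ is then split epic, and hence so is $a\otimes\ell^*(\xi^{\otimes q}\otimes A_m)=0$. Thus $a\otimes\ell^*A_m\in\cP$, which is impossible since $\cP$ is prime. So $\cP$ lifts to $[\Ga/H]$, and we apply Lemma~\ref{lem:gerbes}.
\end{proof}

\begin{Prop}\label{prop:elementary}
	If $H$ is unipotent then every $\cP\in\Spc(BH)$ lifts to $BE$ for some $K'\supseteq K$ and some elementary subgroup $E\subseteq H_{K'}$.
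\end{Prop}

\begin{proof}
	Repeatedly lift $\cP$ to a proper subgroup over a larger field. This process stops, as one sees by working over the union of the fields. So we may assume that $\cP$ lifts to no proper subgroup over any extension, and by Lemma~\ref{lem:rational} that it is rational. We will show that $H$ is elementary. Define linear forms on $L=L(H)$ by
	\[
		\phi_i(\ell)\coloneqq\chi(\beta(F^i\ell))^{1/p^{i+1}}\qquad(i\ge0).
	\]
	By Lemma~\ref{lem:torsor} their common kernel is zero. Hence they span the dual of each finite-dimensional subspace of $L$.

	Let $\Phi$ be the intersection of the kernels of all $\ell\in L$. Then $E=H/\Phi$ is elementary and $L(E)=L$. If $\Phi\neq1$ then $H^1(\Phi,K)^E\ne0$, since $\Phi$ and $E$ are unipotent. By the five-term exact sequence it therefore suffices to show that $H^2(E,K)\to H^2(H,K)$ is injective. Let $\zeta$ be in the kernel. Regard $\chi$ as defined on $H^*(E,K)$. It vanishes on every class obtained from $\zeta$ by Steenrod operations.

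	Suppose $p$ is odd and write $\zeta=\beta(\ell)+\sum_k\ell_k\ell_k'$. As $\chi$ kills odd classes, $0=\chi((P^0)^i\zeta)=\phi_i(\ell)^{p^{i+1}}$ for all $i$. So $\ell=0$. Put $\zeta_1=\beta P^0\zeta$ and $\zeta_{j+1}=P^{p^{j-1}}\zeta_j$. The Cartan formula gives
	\begin{align*}
		\zeta_j&=\textstyle\sum_k\big(\beta(\ell_k)^{p^{j-1}}F^j\ell_k'-\beta(\ell_k')^{p^{j-1}}F^j\ell_k\big),\\
		\beta P^{p^{j-1}}\zeta_j&=\textstyle\sum_k\big(\beta(\ell_k)^{p^{j}}\beta(F^j\ell_k')-\beta(\ell_k')^{p^{j}}\beta(F^j\ell_k)\big).
	\end{align*}
	The value of $\chi$ on the last class is $\omega(\phi_0,\phi_j)^{p^{j+1}}$, where $\omega=\sum_k\ell_k\wedge\ell_k'$. Repeating the computation with $(P^0)^i\zeta$, we find $\omega(\phi_i,\phi_{i+j})=0$ for all $i\ge0$ and $j\ge1$. So $\omega=0$ and $\zeta=0$.

	If $p=2$ then $\zeta$ is the image of a quadratic form $\omega=\sum_k\ell_k\ell_k'\in\Sym^2L$. Evaluating $\chi$ on $(\mathrm{Sq}^0)^i\zeta$ gives $\omega(\phi_i)=0$. Moreover
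	\[
		\mathrm{Sq}^{2^{j-1}}\cdots\mathrm{Sq}^2\,\mathrm{Sq}^1\zeta=\textstyle\sum_k\big(\ell_k^{2^j}F^j\ell_k'+(\ell_k')^{2^j}F^j\ell_k\big),
	\]
	so, as before, the polar form of $\omega$ vanishes on each pair $(\phi_i,\phi_{i+j})$. Again $\omega=0$.
\end{proof}

\begin{Thm}\label{thm:surjective}
	For every stack $\cX$ the map $\pi:\Pi(\cX)\to\Spc(\cX)$ is surjective. Hence $M\in\ser N$ if and only if $\sigma(M)\subseteq\sigma(N)$.
\end{Thm}

\begin{proof}
	By Lemma~\ref{lem:gerbes} we may assume $\cX=BG$ with $G\subseteq\GL_n$ over $K$. Let $U\subset B\subset\GL_n$ be the unitriangular and triangular subgroups. The map $\GL_n/U\to\GL_n/B$ is a torsor under a torus, and $R\Gamma(\GL_n/B,\cO)=K$. So $\cO\to Rf_*\cO$ is split monic for $f:[G\backslash\GL_n/U]\to BG$, and every prime lifts along $f$. Applying Lemma~\ref{lem:gerbes} again, we may assume that $G$ is unipotent. In characteristic $p$ we conclude by Proposition~\ref{prop:elementary} and Lemma~\ref{lem:elementary}(a).

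	In characteristic zero the fiber functor detects $\otimes$-nilpotence. Indeed, by duality it suffices to consider $g:\unit\to M$. If $g$ is zero on cohomology then it factors through $\tau^{\le-1}M$. Since $G$ has cohomological dimension at most $\dim G$, it follows that $g^{\otimes m}=0$ for $m>\dim G$.
\end{proof}

\section{Supports of direct images}\label{sec:direct}

\begin{Prop}\label{prop:direct}
	Let $f:\cY\to\cX$ be either a flat proper representable morphism or a closed immersion into a regular stack. For every $N\in\Perf(\cY)$ we have
	\[
		\sigma(Rf_*N)\subseteq f(\sigma(N))=\sigma(Rf_*(N\otimes N^\vee)).
	\]
\end{Prop}

\begin{proof}
	In both cases $Rf_*$ preserves perfect complexes. The algebra $N\otimes N^\vee$ has the same support as $N$. It is a module over $f^*Rf_*(N\otimes N^\vee)$, so it lies in the ideal generated by this object. This gives $f(\sigma(N))\subseteq\sigma(Rf_*(N\otimes N^\vee))$, and it remains to prove the first inclusion. Let $(x,v)\in\sigma(Rf_*N)$.

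	If $f$ is a closed immersion then $x$ lies in $\cY$, and the derived fiber product $BG_x\times_\cX\cY$ has classical truncation $BG_x$. Its structure sheaf has only finitely many nonzero homotopy sheaves $T_j$, because $\cX$ is regular. By base change, its Postnikov tower gives $(Rf_*N)_x$ a finite filtration with quotients $T_j\otimes N_x[j]$. Hence $(x,v)\in\sigma(N)$.

	Now let $f$ be flat. In characteristic zero the claim is immediate from base change. In characteristic $p$, base change and Lemma~\ref{lem:elementary} reduce us to $\cX=BE$, with $E$ elementary over $K$ and $v$ defined over $K$. Since $Rf_*N\notin\cP(x,v)$, Lemma~\ref{lem:criterion} shows that $\cP(x,v)\in\varphi(\supp N)$. By Theorem~\ref{thm:surjective} there is a point of $\sigma(N)$ whose image $w$ in $\Pi(BE)$ defines the same prime as $v$. By Lemma~\ref{lem:elementary}(b), $w$ is a rescaling of $v$.
\end{proof}

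\begin{Rem}
	Concretely, $(x,v)\in f(\sigma(N))$ means that, after a field extension, $v$ fixes a point $y$ of the fiber $\cY_x$ and $(y,v)\in\sigma(N)$.
\end{Rem}

\section{The support of the Steinberg module}\label{sec:steinberg}

\begin{Not}\label{not:steinberg}
	Let $\St$ be the Weyl module of $G=\GL_n$ with highest weight $(p-1)(n-1,\ldots,1,0)$. It is defined over $\bZ$, so each vector bundle $\cW$ of rank $n$ has an associated bundle $\St(\cW)$. In characteristic $p$ this is the Steinberg module, and the following are standard \cite[II.3.18, II.3.19, II.10.2]{Jan03}:
	\begin{enumerate}
		\item It is simple, with character $\prod_{a<b}(z_a^p-z_b^p)/(z_a-z_b)$.
		\item For a Borel subgroup $B$, its restriction to $G_1B$ is induced from a character of $B$. Here $G_1$ is the first Frobenius kernel.
		\item It is freely generated by a highest weight vector over the restricted enveloping algebra of the negative nilpotent radical.
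	\end{enumerate}
\end{Not}

\begin{Thm}\label{thm:steinberg}
	A flow $(\theta_0,\theta_1,\ldots)$ in $\GL_n$ of characteristic $p$ lies in $\sigma(\St)$ if and only if $\theta_0=0$.
\end{Thm}

\begin{proof}
	We regard a flow as a vector space $W$ with operators $\theta_i$, and call it \emph{singular} if it lies in the support of $\St(W)$.

	\emph{Step 1: $W\oplus W'$ is singular if and only if both $W$ and $W'$ are.} A highest weight vector of $\St(W\oplus W')$ generates, under the Levi subgroup $\GL(W)\times\GL(W')$, a twist $S$ of $\St(W)\otimes\St(W')$ by a character. Let $\mathfrak n$ be the nilpotent radical of the negative parabolic. The multiplication map $u(\mathfrak n)\otimes S\to\St(W\oplus W')$ is equivariant for the Levi subgroup, and it is bijective by (c). Since $u(\mathfrak n)$ has a trivial direct summand, $\St(W\oplus W')$ and $\St(W)\otimes\St(W')$ have the same support on the Levi subgroup.

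	\emph{Step 2: if $W$ is singular, then every subspace stable under $\theta_1,\theta_2,\ldots$ is stable under $\theta_0$.} Extend the subspace to a full flag stable under $\theta_1,\theta_2,\ldots$, with stabilizer $B$. Since $t^p=0$, the image of $v$ under Frobenius does not involve $\theta_0$, so $v$ is a flow in $G_1B$. By (b), $\St(W)$ is a direct image along the finite flat morphism $BB\to B(G_1B)$. By Proposition~\ref{prop:direct}, $v$ fixes the unique point of $G_1B/B$. So $v$ lies in $B$, and $\theta_0$ preserves the flag.

	\emph{Step 3: if $\theta_0=0$ then $W$ is singular.} By Lemma~\ref{lem:closed}, being singular depends on only finitely many $\theta_i$. So we may assume that $\theta_i=0$ for $i>r$. Suppose first that $W$ is free over $K[\theta_1,\ldots,\theta_r]/(\theta_1^p,\ldots,\theta_r^p)$. Grade $W$ by placing its generators in degree $0$ and giving $\theta_i$ degree $p^{-i}$. The degrees $d_1,\ldots,d_n$ of a homogeneous basis then lie in $[0,1)$. The flow $v$ is homogeneous when $t$ is given degree $-1$, so $\theta(v)$ has degree $1$ on the graded vector space $\St(W)$. If it acted freely, the graded dimension $\sum_dm_dz^d$ of $\St(W)$ would be divisible by $1+z+\cdots+z^{p-1}$, and we would have $\sum_dm_de^{2\pi\sqrt{-1}\,d/p}=0$. This sum is the value of the character (a) at $z_a=e^{2\pi\sqrt{-1}\,d_a/p}$. A factor of the character vanishes only when $z_a/z_b$ is a nontrivial $p$-th root of unity. This cannot happen, since $|d_a-d_b|<1$. So $W$ is singular.

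	In general there is an exact sequence $0\to W'\to W''\to W\to0$ with $W''$ free. Then $W\oplus W'$ lies in the closure of the conjugacy class of $W''$, so it is singular by Lemma~\ref{lem:closed}. By Step~1, $W$ is singular.

	\emph{Step 4: the converse.} Let $(W,\theta_0,\theta_1,\ldots)$ be singular. By Steps~1 and~3, so is its direct sum with $(W,0,\theta_1,\ldots)$. The diagonal in $W\oplus W$ is stable under $\theta_i\oplus\theta_i$ for $i\ge1$. By Step~2 it is stable under $\theta_0\oplus0$, which means that $\theta_0=0$.
\end{proof}

The next step replaces the condition $\theta_0=0$ by the condition that $\theta_0$ lies on a variable line.

\begin{Prop}\label{prop:line}
	Let $\bP$ be the projective space over $\bZ$ of lines in $\gl_n$. There is a perfect complex $\mathcal E$ on $[\bP/\GL_n]$ such that $\sigma(\mathcal E)$ consists of the pairs $([a],v)$ of characteristic $p$ with $a^p=0$ and $\theta_0\in Ka$.
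\end{Prop}

\begin{proof}
	Let $\mathcal N\subseteq\bP_{\Fp}$ be the reduced closed subscheme where $a^p=0$. For $[a]\in\mathcal N$, the Lie algebra element $a$ acts on $\St$ as $\theta(\exp(ta))$. By Theorem~\ref{thm:steinberg} it acts freely. So the action map $\St\otimes\cO\to\St\otimes\cO(1)$ has constant rank on $\mathcal N$, and its kernel $\mathcal Q$ is an equivariant vector bundle with fibers $\ker(a)$.

	Let $v$ be a flow fixing $[a]\in\mathcal N$. As $\GL_1$ has no nontrivial flows, $v$ fixes $a$, so $a$ commutes with every $\theta_i$. For $c\in K$, the product $v_c\coloneqq v\cdot\exp(-cta)$ is the flow with coordinates $(\theta_0-ca,\theta_1,\theta_2,\ldots)$. In any representation, $\exp(-cta)$ involves only integral powers of $t$. Hence on $\St$ we have
	\[
		\theta(v_c)=u-ca,\qquad\text{where }u\coloneqq\theta(v).
	\]
	Thus $\St$ is a module over $K[u,a]/(u^p,a^p)$ which is free over $K[a]/a^p$. Such a module is free if and only if $\ker(a)\cong\St/a\St$ is free over $K[u]/u^p$. On the other hand, by Remark~\ref{rem:rank}(b) it is free if and only if each $u-ca$ acts freely. By Theorem~\ref{thm:steinberg} this means that $\theta_0\neq ca$ for all $c$. So $\sigma(\mathcal Q)$ is the required set. As $[\bP/\GL_n]$ is regular, Proposition~\ref{prop:direct} allows us to take for $\mathcal E$ the direct image of $\mathcal Q\otimes\mathcal Q^\vee$.
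\end{proof}

\section{Admissible sets are supports}\label{sec:realization}

In this section $\cX=[X/\GL_n]$ with $X$ quasi-affine.

\begin{Not}
	On a stack with the resolution property, each closed subset $C$ is the zero locus of a map from a vector bundle to $\cO$. Let $\Kos(C)$ be the Koszul complex of such a map. It is acyclic away from $C$, and its fiber at a point of $C$ has $\unit$ as a direct summand. So $\sigma(\Kos(C))$ consists of all $(x,v)$ with $x\in C$.
\end{Not}

\begin{Not}\label{not:W}
	For $r\ge1$ let $W=W_{p,r}\coloneqq\bigoplus_{i<r}\Sym^{p^i}(\bZ^n)$, and let $\cW=\cW_{p,r}$ be the associated vector bundle on $\cX$. In characteristic $p$, the $p^i$-th powers span a copy of the $i$-th Frobenius twist of $K^n$ inside the $i$-th summand. On this subspace, $\theta(v)$ acts by the matrix obtained from $\theta_i$ by raising each entry to the power $p^i$. Thus the single operator $\theta(v)|_W$ determines $\theta_0,\ldots,\theta_{r-1}$.
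\end{Not}

\begin{Prop}\label{prop:one-prime}
	If $Z$ is admissible then, for each $p$, the set $Z_p$ is the support of a perfect complex on $\cX$.
\end{Prop}

\begin{proof}
	Regard $Z_p$ as a closed subset of $V_p$. By Remark~\ref{rem:coordinates} it is defined by equations in $x$ and $\theta_0,\ldots,\theta_{r-1}$ for some $r$. By Notation~\ref{not:W}, and since Frobenius is a universal homeomorphism, it is the preimage of a closed set under
	\[
		e:V_p\to X\times\End(W),\qquad(x,v)\mapsto(x,\theta(v)|_W).
	\]
	Hence $Z_p=e^{-1}(C)$, where $C$ is the closure of $e(Z_p)$. The set $C$ is stable under $\GL_n$ and under scalar multiplication, and it lies in characteristic $p$. Let $C_0\subseteq|\cX|$ be its intersection with the zero section. By Theorem~\ref{thm:steinberg}, the support of $\St(\cW)\otimes\Kos(C_0)$ is the part of $Z_p$ where $\theta(v)|_W=0$.

	Let $f:\cY\to\cX$ be the projective bundle of lines in $\End(\cW)$. The cone $C$ defines a closed subset $\bP(C)$ of $\cY$. Let $N$ be the tensor product of $\Kos(\bP(C))$ with the pullback of the complex $\mathcal E$ of Proposition~\ref{prop:line} for the group $\GL(W)$. By Proposition~\ref{prop:direct}, $(x,v)$ lies in the support of $Rf_*(N\otimes N^\vee)$ if and only if, after a field extension, $v$ fixes a line $Ka\subseteq C_x$ with $a^p=0$ and $\theta(v)|_W\in Ka$. This condition implies that $(x,v)\in e^{-1}(C)=Z_p$. Conversely, it holds at every point of $Z_p$ with $\theta(v)|_W\ne0$: take $a=\theta(v)|_W$, which commutes with $v$. The direct sum of our two complexes therefore has support $Z_p$.
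\end{proof}

\begin{Thm}\label{thm:resolution}
	If $\cX$ has the resolution property, then the sets $\sigma(M)$ for $M\in\Perf(\cX)$ are exactly the admissible sets. Consequently $\overline\Pi(\cX)\to\Spc(\cX)$ is a homeomorphism.
\end{Thm}

\begin{proof}
	To show that $\sigma(M)$ is admissible, only condition (c) remains to be checked (Lemma~\ref{lem:closed}). Let $C=\sigma(M)^0$, so that $\sigma(M)\subseteq\sigma(\Kos(C))$. The constructible set $\supp(\Kos(C))\setminus\supp(M)$ has proconstructible image under the spectral map $\Spc(\cX)\to\Spec(\bZ)$. By Theorem~\ref{thm:surjective} this image omits the generic point. It is therefore finite, which is condition (c).

	Conversely, let $Z$ be admissible and let $\Sigma$ be the finite set of primes excluded in condition (c). Choose $r$ such that, for each $p\in\Sigma$, the set $Z_p$ is defined by equations in $x$ and $\theta_0,\ldots,\theta_{r-1}$. Put
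	\[
		M\coloneqq\Kos(Z^0)\otimes\bigotimes_{p\in\Sigma}\St_p(\cW_{p,r}),
	\]
	where $\St_p$ is the integral representation of Notation~\ref{not:steinberg} for the prime $p$. Then $\sigma(M)^0=Z^0$. If $(x,v)\in\sigma(M)$ has characteristic $p\in\Sigma$, then $x\in Z^0$ and $\theta_0=\cdots=\theta_{r-1}=0$ by Theorem~\ref{thm:steinberg}, so $(x,v)\in Z$. Hence $\sigma(M)\subseteq Z$. As $\sigma(M)$ is admissible, the two sets agree in characteristic zero and in all but finitely many positive characteristics. We add to $M$ the complexes which Proposition~\ref{prop:one-prime} provides for the remaining primes.

	Finally, $\pi$ is a surjection onto a $T_0$ space, and the basic closed sets of its source are exactly the preimages of the basic closed sets of its target. So it induces a homeomorphism on the largest $T_0$ quotient.
\end{proof}

\section{Envelopes are quotient maps}\label{sec:envelopes}

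We now remove the resolution property. The following result and its proof are a variant of \cite[Theorem~4.1]{San25}, which is the case where $\unit$ is a direct summand of $f_*\unit$.

\begin{Prop}\label{prop:quotient}
	Let $f^*:\cT\to\cS$ be a geometric functor such that $\unit$ lies in the thick subcategory generated by the image of $f_*$. Then $\varphi$ is a spectral quotient map. That is, $\varphi$ is surjective, and a subset of $\Spc(\cT^c)$ is Thomason closed if its preimage is.
\end{Prop}

\begin{proof}
	By the projection formula $f^*$ is conservative, so $\varphi$ is surjective. The projection formula also shows that the hypothesis passes to $\cT|_U\to\cS|_{\varphi^{-1}(U)}$ for each quasi-compact open $U$. By \cite[Proposition~2.16]{San25} it is then enough to treat subsets of the form $C=\supp(a)\setminus\supp(b)$. Let $\ee\to\unit\to\ff$ be the idempotent triangle for $\supp(b)$. By \cite[Proposition~2.29]{PSW22}, $C$ is Thomason closed if and only if the connecting map $\delta:\ff\otimes a\to\Sigma\ee\otimes a$ is zero.

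	Suppose $\varphi^{-1}(C)$ is Thomason closed, so that $f^*\delta=0$. Then $c\coloneqq f^*(\ff\otimes a)$ is a direct summand of $f^*a$, and hence dualizable. It is annihilated by $f^*\ee$, and therefore so is its dual. For every $s\in\cS$ we obtain
	\[
		\Hom^*(\ff\otimes a,\ee\otimes a\otimes f_*s)=\Hom^*(\unit,c^\vee\otimes f^*\ee\otimes f^*a\otimes s)=0.
	\]
	By hypothesis we may replace $f_*s$ by $\unit$ on the left. Hence $\delta=0$.
\end{proof}

\begin{Def}
	An \emph{envelope} is a proper representable morphism $f:\cY\to\cX$ such that $\cX$ has a finite stratification by reduced locally closed substacks over each of which $f$ has a section.
\end{Def}

\begin{Lem}\label{lem:envelope}
	Let $f:\cY\to\cX$ be an envelope.
	\begin{enumerate}
		\item $\Spc(\cY)\to\Spc(\cX)$ is a spectral quotient map.
		\item A subset $Z\subseteq\Pi(\cX)$ is admissible if and only if $f^{-1}(Z)\subseteq\Pi(\cY)$ is.
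	\end{enumerate}
\end{Lem}

\begin{proof}
	(a): We claim that each coherent sheaf $\cF$ lies in the thick subcategory generated by the $Rf_*\mathcal G$ with $\mathcal G$ coherent. Use noetherian induction on the support. We may assume that $\cF$ is a sheaf on an integral closed substack $\cZ$. The closure of a section over a dense open of $\cZ$ is a closed substack of $\cY$ with a proper birational map $g$ to $\cZ$. The cone of $\cF\to Rg_*g^*\cF$, with $g^*$ underived, has bounded coherent cohomology with smaller support. This proves the claim. Take $\cF=\cO$, apply $h$, and use Proposition~\ref{prop:quotient}.

	(b): Suppose $f^{-1}(Z)$ is admissible. The sections show that $\Pi(\cY)\to\Pi(\cX)$ is surjective, and $|\cY|\to|\cX|$ is closed. This gives conditions (a) and (c) of Definition~\ref{def:admissible} for $Z$. Now consider a family over $A$. It lifts to $\cY$ over each member of a finite cover of $\Spec(A)$ by constructible reduced affine subschemes, so the preimage of $Z$ is constructible. To see that it is closed under specialization we may assume that $A$ is a valuation ring, with fraction field $K$. Over $K$, a section provides a point $y$ of the fiber $\cY_x$ which is fixed by $v$. It extends over $A$ by properness. The equalizer of $vy$ and $y$ is a closed subscheme of $\Spec(A\ser t)$ whose ideal maps to zero in $K\ser t$. As $A\ser t\to K\ser t$ is injective, $vy=y$. So the family lifts to $\cY$, and the preimage of $Z$ is closed.
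\end{proof}

Lacking a reference for the Chow lemma we need, we include a proof. It uses the classical device of flattening by Grassmannians and Hilbert schemes.

\begin{Prop}\label{prop:chow}
	Every stack $\cX$ has an envelope with the resolution property.
\end{Prop}

\begin{proof}
	By noetherian induction it suffices to assume that $\cX$ is integral and to find a proper representable birational morphism to $\cX$ whose source has the resolution property. Choose a smooth surjection $q:X\to\cX$ with $X$ affine. Then $q$ is affine, so $q_*\cO$ is a flat algebra whose formation commutes with base change. Choose a coherent subsheaf $\cF\subseteq q_*\cO$ which contains $1$ and generates the algebra. It is locally free, of rank $n$ say, over a dense open. Let $\cY$ be the closure of this open in the Grassmannian of rank $n$ quotients of $\cF$, let $\mathcal V$ be the universal quotient, and let $Y$ be its frame bundle. Thus $\cY=[Y/\GL_n]$.

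	\emph{Step 1: $Y$ is a separated algebraic space.} The kernel of $\cF_\cY\to\mathcal V$ is torsion, so it maps to zero in the flat sheaf $(q_*\cO)_\cY$. Hence each $y\in Y(T)$, lying over $x\in\cX(T)$, defines a closed immersion $\iota_y:X_x\to\bA^n_T$, where $X_x\coloneqq X\times_\cX T$. This is compatible with isomorphisms. Let $y'\in Y(T)$ lie over $x'$. Locally on $T$ we may choose a section $a$ of $X_x$. The map $\psi\mapsto\psi(a)$ identifies $\Isom(x,x')$ with the preimage of a section under $X_{x'}\to X\times T$. So we have closed immersions
	\[
		\Isom(y,y')\to\Isom(x,x')\to X_{x'}\xrightarrow{\iota_{y'}}\bA^n_T.
	\]
	The composite factors through the section $\iota_y(a)$. Therefore $\Isom(y,y')\to T$ is a closed immersion.

	\emph{Step 2: $Y$ has an equivariant quasi-projective modification.} The space $X'\coloneqq X\times_\cX Y$ is a smooth cover of $Y$. It parametrizes certain surjections $q^*\cF\to\cO^n$ over $X$. After choosing generators for $\cO(X)$ and for $q^*\cF$, it is thus a locally closed invariant subscheme of a representation of $\GL_n$, and so of a projective space $\bP$ with linear action. By Step~1, $X'\to Y\times\bP$ is an immersion. Its schematic closure is flat over an invariant dense open of $Y$. This open therefore maps equivariantly to a projective Hilbert scheme $\mathrm{Hilb}$ of $\bP$. Let $Y'\subseteq Y\times\mathrm{Hilb}$ be the closure of the graph.

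	The universal family over $Y'$ is the strict transform of the closure of $X'$. It contains $X'\times_YY'$ as an open subspace, since the latter is flat over $Y'$. So for $(y,z)\in Y'(K)$, the fiber $X'_y$ is a nonempty open subset of the subscheme of $\bP_K$ classified by $z$. Distinct points $y$ have disjoint fibers $X'_y$, so only finitely many occur for a given $z$. Thus $Y'\to\mathrm{Hilb}$ is quasi-finite and separated, and hence quasi-affine by Zariski's main theorem. It follows that $Y'$ is a scheme with a linearized ample line bundle, so $[Y'/\GL_n]$ has the resolution property \cite{Tho87,Gro17}. It is proper, representable and birational over $\cX$.
\end{proof}

\begin{Thm}\label{thm:general}
	Let $\cX$ be any stack. A subset $C\subseteq\Spc(\cX)$ is Thomason closed if and only if $\pi^{-1}(C)$ is admissible.
\end{Thm}

\begin{proof}
	Choose an envelope $f:\cY\to\cX$ with the resolution property. By Lemma~\ref{lem:envelope}(a), $C$ is Thomason closed if and only if $\varphi^{-1}(C)$ is. By Theorems~\ref{thm:surjective} and~\ref{thm:resolution}, this holds if and only if $\pi^{-1}\varphi^{-1}(C)=f^{-1}\pi^{-1}(C)$ is admissible. Now use Lemma~\ref{lem:envelope}(b).
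\end{proof}

\begin{Thm}\label{thm:regular}
	If $\cX$ is a locally closed substack of a regular stack, then the sets $\sigma(M)$ are exactly the admissible sets, and $\overline\Pi(\cX)\to\Spc(\cX)$ is a homeomorphism.
\end{Thm}

\begin{proof}
	An admissible set for a closed substack is admissible for the ambient stack, and perfect complexes can be restricted. So we may assume that $\cX$ is regular. By Theorem~\ref{thm:general}, it suffices to show that each admissible $Z$ is the preimage of \emph{some} subset of $\Spc(\cX)$.

	The sections of the envelope of Proposition~\ref{prop:chow} show that $\cX$ has a finite stratification by substacks $\mathcal U$ with the resolution property. For every closed substack $\cZ$, the sheaf $\cO_\cZ$ is perfect on $\cX$, with support $\Pi(\cZ)$ by Proposition~\ref{prop:direct}. Hence $\Pi(\mathcal U)$ is a difference of two supports. By Theorem~\ref{thm:resolution} there is an $N\in\Perf(\mathcal U)$ with $\sigma(N)=Z\cap\Pi(\mathcal U)$. Push $N\otimes N^\vee$ forward to an open substack of $\cX$ in which $\mathcal U$ is closed. By Proposition~\ref{prop:direct} this does not change the support. The result extends to a bounded complex of coherent sheaves $M$ on $\cX$, which is perfect since $\cX$ is regular. Then $Z\cap\Pi(\mathcal U)=\sigma(M)\cap\Pi(\mathcal U)$. Thus $Z$ is a Boolean combination of supports, as required.
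\end{proof}

\part{Applications and examples}\label{part:II}

\section{The comparison map is an affinization}\label{sec:comparison}

In this section $\cX=[X/\GL_n]$ is defined over $\Fp$, with $X$ quasi-affine, and $V=V_p$ is the scheme of Remark~\ref{rem:coordinates}.

\begin{Not}
	Rescaling grades $\Gamma(V,\cO)$ by the nonnegative elements of $\bZ[1/p]$, with the entries of $\theta_i$ in degree $p^{-i}$. For any $\Fp$-algebra $A$, the even part of $\mathrm{Ext}^*_{A[u]/u^p}(A,A)$ is $A[\tau]$ with $|\tau|=2$. A class $\zeta\in H^{2d}(\cX,\cO)$ is represented by a roof of complexes of vector bundles. So each family over $A$ restricts it to a multiple $\zeta(x,v)\tau^d$, and rescaling by $c$ multiplies the coefficient by $c^{pd}$. We obtain a ring homomorphism
	\[
		\psi:H^{\mathrm{even}}(\cX,\cO)\to\Gamma(V,\cO)^{\GL_n}
	\]
	which sends $H^{2d}$ to degree $pd$. The cone of $\tau^d$ is perfect, so $(x,v)\in\sigma(\cone(\zeta))$ if and only if $\zeta(x,v)=0$. This is the description of $\rho$ given in Theorem~\ref{thm:intro-quillen}; an odd class lies in a prime if and only if its square does.
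\end{Not}

\begin{Rem}\label{rem:nilpotent}
	A morphism $\zeta$ from $\unit$ to an invertible object acts nilpotently on every object of $\ser{\cone(\zeta)}$; see \cite[Section~2]{Bal10}. By Theorem~\ref{thm:surjective}, it therefore acts nilpotently on $N$ whenever $\sigma(N)\subseteq\sigma(\cone(\zeta))$.
\end{Rem}

We will need a descent lemma. It uses $p$-th powers in the same way as the proof of the centrality of $v_n$-self maps in \cite{HS98}. Write $\pi_0\coloneqq\Hom(\unit,-)$.

\begin{Lem}\label{lem:descent}
	Let $M$ be a compact $\mathbb E_1$-algebra with full support in an $\Fp$-linear rigidly-compactly generated tt-$\infty$-category. Let $y\in\pi_0M$ be such that $y\otimes1-1\otimes y\in\pi_0(M\otimes M)$ is nilpotent. Then $y^q$ is in the image of $\pi_0\unit$ for some power $q$ of $p$.
\end{Lem}

\begin{proof}
	Let $I\to\unit$ be the fiber of the unit of $M$. It vanishes on $M$, so it is $\otimes$-nilpotent, because $\unit\in\ser M$. Define algebras by $M_1=M$ and $M_{k+1}=M_k\times_{M_k\otimes M}M$. The fiber of $\unit\to M_k$ is $I^{\otimes k}$.

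	We construct $z_k\in\pi_0M_k$ such that $z_k\otimes1-1\otimes y^q$ is nilpotent in $\pi_0(M_k\otimes M)$ for some power $q$ of $p$, starting from $z_1=y$. The two terms commute. So after replacing $z_k$ and $y^q$ by suitable $p^m$-th powers we have $z_k\otimes1=1\otimes y^q$, and the pair $(z_k,y^q)$ lifts to an element $z_{k+1}\in\pi_0M_{k+1}$. The element $z_{k+1}\otimes1-1\otimes y^q$ has nilpotent image in each of the three algebras of which $M_{k+1}\otimes M$ is the pullback. An element is nilpotent exactly when its telescope vanishes, and telescopes commute with pullbacks. So this element is nilpotent, and the induction continues.

	For large $k$ the map $I^{\otimes k}\otimes I\to I$ is zero, and hence so is the composite $M_{k+1}\to M\to\Sigma I$. Thus the image $y^q$ of $z_{k+1}$ comes from $\pi_0\unit$.
\end{proof}

\begin{Thm}\label{thm:quillen}
	The homomorphism $\psi$ is an $F$-isomorphism.
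\end{Thm}

\begin{proof}
	It suffices to consider homogeneous elements. If $\psi(\zeta)=0$ then $\cone(\zeta)$ has full support, so $\zeta$ is nilpotent by Remark~\ref{rem:nilpotent}.

	Let $g$ be a homogeneous invariant function. After passing to a $p^m$-th power, its degree is $pd$ for an integer $d\ge0$. The idea is to realize the graph of $g$ as a support. Let $\cX'=\cX\times B(\bZ/p)$. By the proof of Lemma~\ref{lem:elementary}, a flow in $\bZ/p$ is determined by its coefficient $c=b_0\in K$. Let $\eta\in H^2(\bZ/p,\Fp)$ be the generator whose value on this flow is $c^p$. The equation
	\begin{equation}\label{eq:graph}
		y_0\,g(x,v)=y_1\,c^{pd}
	\end{equation}
	defines an admissible subset of $\Pi(\cX'\times\bP^1)$. By Theorem~\ref{thm:resolution} it is the support of a perfect complex $N$. Replacing $N$ by $N\otimes N^\vee$, we may assume that it is an $\mathbb E_1$-algebra. Let $f:\cX'\times\bP^1\to\cX'$ be the projection. By Proposition~\ref{prop:direct}, the algebra $M\coloneqq Rf_*N$ has full support.

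	From now on we work in the finite localization $\cT(\cX')[\eta^{-1}]$. The cone of $y_0:Rf_*N(j)\to Rf_*N(j+1)$ is the restriction of $N$ to $y_0=0$. Its support lies in the locus $c=0$, so it vanishes once $\eta$ is inverted. Thus $y_0$ acts invertibly, and we have an element $y\coloneqq y_1/y_0\in\pi_0M$. On $\cX'\times\bP^1\times\bP^1$, the section $\eta\cdot(y_1y_0'-y_0y_1')$ vanishes on the support of $N\boxtimes N$, so it acts nilpotently on this complex by Remark~\ref{rem:nilpotent}. By the K\"unneth formula, $y\otimes1-1\otimes y$ is nilpotent in $\pi_0(M\otimes M)$.

	By Lemma~\ref{lem:descent}, some $y^q$ is the image of an element $z$ of degree zero in $(H^*(\cX,\cO)\otimes H^*(\bZ/p,\Fp))[\eta^{-1}]$. After taking one more $p$-th power, we may write $z=\sum_j\zeta_j\eta^{-j}$ with $\zeta_j\in H^{2j}(\cX,\cO)$. For large $m$, the section $\eta^m(zy_0^q-y_1^q)$ annihilates the unit of $N$ by adjunction, and hence acts as zero on $N$. It therefore vanishes at each point of $\sigma(N)$. By \eqref{eq:graph} this means that
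	\[
		\textstyle\sum_j\zeta_j(x,v)\,c^{-pj}=g(x,v)^q\,c^{-pdq}
	\]
	for all $(x,v)$ and all $c\neq0$. Comparing powers of $c$, we obtain $\psi(\zeta_{dq})=g^q$.
\end{proof}

\begin{Cor}\label{cor:git}
	Let a reductive group $G$ over a field of characteristic $p$ act on a finitely generated commutative algebra $A$. Then
	\[
		\rho:\Spc([\Spec(A)/G])\to\Spec^hH^*(G,A)
	\]
	is a closed quotient map, and each of its fibers has a unique closed point.
\end{Cor}

\begin{proof}
	Embed $G$ in $\GL_n$. Then $X=\GL_n\times^G\Spec(A)$ is affine, and hence so is $V$. Since $\GL_n$ is geometrically reductive, the map $V\to\Spec\Gamma(V,\cO)^{\GL_n}$ is surjective. Moreover, it sends invariant closed sets to closed sets and preserves their intersections \cite[Theorems~5.3.1 and~9.1.4]{Alp14}. A set stable under rescaling is sent to the zero set of a homogeneous ideal. By Theorems~\ref{thm:surjective} and~\ref{thm:quillen}, it follows that $\rho$ is closed and surjective, and that $\rho(C_1\cap C_2)=\rho(C_1)\cap\rho(C_2)$ for closed sets $C_1$ and $C_2$. So any two points in a fiber have a common specialization in that fiber.
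\end{proof}

\section{Examples}\label{sec:examples}

\begin{Exa}
	Suppose that no stabilizer at a point of positive characteristic has a nontrivial unipotent subgroup. By Lemma~\ref{lem:elementary} all flows are trivial, so $\Pi(\cX)=|\cX|$. This is the answer found in \cite{Tho97,Hal16,HR17}.
\end{Exa}

\begin{Exa}
	The flows in $\bZ/p$ are the series $\sum_{i\ge0}(ct)^{1/p^i}$. These are the Artin--Schreier roots considered in \cite{Abh56}. Every flow in a finite group lies in an elementary abelian $p$-subgroup, and the flows in $(\bZ/p)^r$ are parametrized by $K^r$, as in Quillen's stratification. In an infinitesimal group of height at most $r$ we have $\theta_i=0$ for $i\ge r$. So its flows are the homomorphisms from $\mathbb G_{a(r)}$, evaluated at $t^{1/p^{r-1}}$, and $\sigma$ is the support variety of \cite{SFB97b}.
\end{Exa}

\begin{Exa}\label{exa:jump}
	In characteristic $p$, let $y\in\Ga$ act on $\bA^3$ by
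	\[
		(s_0,s_1,z)\mapsto(s_0,s_1,z+s_0y+s_1y^p).
	\]
	According to the vanishing of $s_0$ and $s_1$, the stabilizer is isomorphic to $\bZ/p$, $\mathbb G_{a(1)}$, the trivial group or $\Ga$. The flow $\sum b_it^{1/p^i}$ fixes a point if and only if $s_0b_i+s_1b_{i+1}^p=0$ for all $i$. Over $s_0=s_1=0$ there is no condition. Blowing up this line, we see that a flow over it lies in the closure of the remaining flows if and only if $\mu_0b_i+\mu_1b_{i+1}^p=0$ for all $i$, for some $[\mu_0:\mu_1]\in\bP^1$. Equivalently, it lies in a subgroup scheme of order $p$. Thus the flows over the line depend on infinitely many parameters, but only a two-parameter family of them is reached by specialization from its complement.
\end{Exa}

\begin{Exa}\label{exa:integral}
	Let $\cX=B\GL_n$ over $\bZ$, with $n\ge2$. Its cohomology ring is $\bZ$, by Kempf vanishing. The fiber of $\rho$ over the generic point is a single point. The fiber over $p$ is the space of sequences of commuting $p$-nilpotent matrices, where two sequences are identified when their orbits under conjugation and rescaling have the same closure. This fiber has infinite Krull dimension, since the generic flows in the Frobenius kernels of a root subgroup form an infinite chain. Its unique closed point is the trivial flow, in agreement with the connectedness theorem \cite[Theorem~1.6]{San25}. The trivial flows form a closed copy of $\Spec(\bZ)$, namely the intersection of the supports of the bundles $\St_p(\cW_{p,r})$. In particular, the point of characteristic zero specializes to no nontrivial flow. This is the opposite of what happens for finite spectra, where the rational point is dense.
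\end{Exa}

\end{document}
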